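\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,booktabs,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\le{\leqslant}\def\ge{\geqslant}
\def\eps{\varepsilon}
\def\d{\,{\rm d}}
\def\T{{\mathbb T}}\def\Z{{\mathbb Z}}\def\N{{\mathbb N}}
\def\sP{{\mathscr P}}\def\sD{{\mathscr D}}\def\sC{{\mathscr C}}
\def\sS{{\mathscr S}}\def\sR{{\mathscr R}}\def\grG{{\mathfrak G}}

\begin{document}
\title[Waring's problem]{On Waring's problem for eighth and higher powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all large natural numbers are sums of at most $32$ eighth powers, so that $G(8)=32$. The same method shows that
\[
G(k)\le \lceil k(\tfrac23\log k+3)\rceil
\]
for every $k\in\N$, and it gives somewhat sharper bounds when $9\le k\le 20$.
\end{abstract}
\maketitle

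\section{Introduction}
Write $G(k)$ for the least $s$ such that all large natural numbers are sums of at most $s$ positive $k$-th powers. It has been expected since the work of Hardy and Littlewood that $G(k)\le 4k$, with equality when $k\ge4$ is a power of $2$. Davenport \cite{Dav} confirmed in 1939 that $G(4)=16$. Upper bounds for general $k$ long remained of order $k\log k$. Wooley \cite{W92} reduced the leading coefficient to $1$, and Br\"udern and Wooley \cite{BW} proved that
\begin{equation}\label{1.1}
G(k)\le\lceil k(\log k+4.20032)\rceil\qquad(k\in\N).
\end{equation}
Very recently, Chow and Dietmann \cite{CD} showed that $G(k)\ll k$. Davidson \cite{D} then obtained $G(k)<6.873k$ for all $k$. After further work of Wooley \cite{W26}, the upper limit of $G(k)/k$ was shown in \cite{DW} to be at most $6.1918$. In this paper we are concerned with exponents of moderate size, and we begin with a sharpening of \eqref{1.1}.

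\begin{theorem}\label{t1}
For every $k\in\N$ one has $G(k)\le\lceil k(\frac23\log k+3)\rceil$.
\end{theorem}

This bound is smaller than $6.873k$ for $k\le300$, and smaller than $6.1918k$ for $k\le 110$. For large $k$ it is of course weaker than the linear bounds.

The method is most effective for eighth powers. Here the bound $G(8)\le42$ of Vaughan and Wooley \cite{VW3} was lowered to $39$ by Wooley \cite{W16} and to $38$ by Davidson \cite{D}. We are able to settle the problem.

\begin{theorem}\label{t2}
One has $G(8)=32$.
\end{theorem}

For the next few exponents, a direct calculation improves a little on Theorem \ref{t1}.

\begin{theorem}\label{t3}
For $9\le k\le20$ one has $G(k)\le H(k)$, with $H(k)$ as in Table \ref{tab}.
\end{theorem}

\begin{table}[h]
\begin{tabular}{ccccccccccccc}
\toprule
$k$&9&10&11&12&13&14&15&16&17&18&19&20\\
$H(k)$&38&44&49&54&59&64&70&75&81&86&92&98\\
earlier&44&50&57&64&70&77&83&80&97&104&110&117\\
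\bottomrule
\end{tabular}\\[6pt]
\caption{New and earlier upper bounds for $G(k)$.}\label{tab}
\end{table}

The last row shows the smallest values known to us, taken from \cite{D,DW}. We have not seen the preprint \cite{W26}, and we know the latest revision of \cite{DW} only from its abstract. Theorem \ref{t2} is best possible, but we do not reach the conjectured bound $4k$ for any $k>8$. In particular, the equality $G(16)=64$ is not proved here.

Our starting point is an idea of Chow and Dietmann \cite{CD}. If $m$ is fixed and not too large, then a Weyl sum of length $X$ can exceed a large value $V$ at only $O(X^2/V^2)$ of the points $\alpha+a/m^k$. Davidson \cite{D} cast this as a recursion for moments, in the manner of Vaughan's iterative method \cite{V89}. Apart from the contribution of small values, two further variables then replace the excess exponent $\Delta$ by $(1-\theta)\Delta$, where $m$ is of size $X^\theta$.

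We show that the same bound $O(X^2/V^2)$ holds for all moduli $m$ of this size \emph{taken together}. A typical modulus thus has a share that is smaller by a factor $X^\theta$, unless its share is the point $\alpha$ alone. In the latter case the sum may be shortened at no cost. In this way $(1-\theta)\Delta$ is replaced by $(1-\theta)\Delta-\theta$, and the recursion reaches $0$ after a few steps. The price is that $\theta$ must be halved, because two moduli now occur at once.

Two difficulties have to be met. First, phases with different moduli are correlated through Gauss sums, and we remove these correlations by subtracting local means. Secondly, a fraction with small denominator belongs to many moduli. We control such fractions by a deletion process.

In \S2 we introduce our exponential sums and record the known mean values from which the recursion starts. Incomplete sums are estimated in \S3, and the large values estimate follows in \S4. The recursion itself is Theorem \ref{t53} in \S5. We apply the circle method in \S6, treat eighth powers in \S7, and prove Theorems \ref{t1} and \ref{t3} in \S8.

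\section{Mean values and permissible exponents}
Fix $k\ge8$, and write $e(z)=e^{2\pi iz}$ and $\T=\mathbb R/\Z$. The letter $p$ denotes a prime. Let $n\in\N$, and let $Y$ be large in terms of all other parameters. Implicit constants may depend on $k$, $n$, $\eps$ and the orders and exponents under discussion. They never depend on $Y$ or on the coefficients of a sum.

As in \cite{CD}, we work with products of primes from disjoint intervals. For $1\le i\le n$, let $\sP_i$ be the set of primes in $(2^iY,2^{i+1}Y]$. For $I\subseteq\{1,\dots,n\}$ put
\[
\sD_I=\Bigl\{\prod_{i\in I}p_i:p_i\in\sP_i\Bigr\},
\]
so that $\sD_\emptyset=\{1\}$. The elements of $\sD_I$ have order $Y^{|I|}$. A \emph{sum of type $I$} is a function
\[
F(\alpha)=\sum_{x\in\sD_I}c_xe(\alpha x^k)\qquad(|c_x|\le1).
\]
We write $M_s(I)$ for the supremum of $\int_\T|F|^s\d\alpha$ over all sums of type $I$.

Let $s\ge2$ be real. We call $\Delta\ge0$ \emph{permissible at order $s$} if, for each $\eps>0$, there is a number $C\ge0$, independent of $n$ and $I$, such that always
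\begin{equation}\label{2.1}
M_s(I)\ll Y^{|I|(s-k+\Delta+\eps)+C}.
\end{equation}
By Parseval's identity, $k-1$ is permissible at order $2$.

Let $U_s(P,R)$ denote the $s$-th moment of the Weyl sum over the $R$-smooth numbers up to $P$. Following \cite{BW}, one calls $\Delta$ \emph{admissible} at order $s$ if, for each $\eps>0$, there is $\eta>0$ such that $U_s(P,R)\ll P^{s-k+\Delta+\eps}$ for $R\le P^\eta$.

\begin{lemma}\label{l21}
An exponent admissible at an even order is permissible at that order. Moreover, the set of pairs $(s,\Delta)$ with $\Delta$ permissible at order $s$ is convex.
\end{lemma}

\begin{proof}
For even $s$, orthogonality gives $M_s(I)\le U_s(P,R)$ with $P\asymp Y^{|I|}$ and $R=2^{n+1}Y$. This yields \eqref{2.1} when $|I|>1/\eta$. For the other sets $I$, the trivial estimate suffices with $C=k/\eta$. The second assertion follows from H\"older's inequality.
\end{proof}

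We use three published families of admissible exponents.

\begin{enumerate}
\item[(a)] By \cite[Lemma 3.2]{W92} (see also \cite[\S2]{W93}), the exponents defined for even $s\ge4$ by $\Delta_4=k-2$ and
\[
\Delta_{s+2}=\Delta_s-\frac{2\Delta_s}{k+\Delta_s}\Bigl(1-\Bigl(\frac{k-\Delta_s}{2k}\Bigr)^k\Bigr)
\]
are admissible.
\item[(b)] Define $\delta(s)>0$ by $\delta(s)+\log\delta(s)=1-s/k$. Then $k\delta(s)$ is admissible for even $s$ (see \cite[Theorem 2.1]{W93} and \cite[(7.1)]{BW}).
\item[(c)] The Appendix to \cite{VW} tabulates numbers $\lambda_t$ for which $\lambda_t-2t+k$ is admissible at order $2t$. For $k=8$ it gives $\lambda_{12}<16.68$. Thus $0.68$ is admissible at order $24$ when $k=8$.
\end{enumerate}

\section{Incomplete exponential sums}
Let $\sR$ be the set of squarefree numbers having at most $2n$ prime factors, all lying in $\sP_1\cup\dots\cup\sP_n$. When $\chi$ is a periodic function on $\Z$, we write $\langle\chi\rangle$ for its mean value.

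\begin{lemma}\label{l31}
Let $r\in\sR$, $q\mid r^k$ and $2\le t\le k$. Suppose that $\Phi\in\Z[x]$ is congruent, modulo each $p\mid q$, to a unit multiple of $x^t$. Put $\chi(x)=1_{(x,r)=1}e(\Phi(x)/q)$. Then $\langle\chi\rangle\ll q^{-1/2}$, and for every interval $\mathcal I$ of length $Z$ one has
\[
\sum_{x\in\mathcal I}\chi(x)=Z\langle\chi\rangle+O(q^{1/2}\log2q).
\]
\end{lemma}

\begin{proof}
Primes dividing $r$ but not $q$ can be removed by M\"obius inversion. This replaces $\Phi(x)$ by $\Phi(dx)$ with $(d,q)=1$, and so preserves the hypothesis. By completing the sum, it then suffices to show that
\[
\sum_{\substack{x\bmod q\\(x,q)=1}}e\bigl((\Phi(x)+bx)/q\bigr)\ll q^{1/2}\qquad(b\in\Z).
\]
Since $q$ has $O(1)$ prime factors, we may assume that $q=p^h$. For $h=1$ we use Weil's bound. For $h\ge2$, observe that $\Phi'(x)+b$ has at most $t-1$ non-zero roots modulo $p$, and that these are simple because $p>k$. By \cite[Lemmata 12.2 and 12.3]{IK}, each root contributes a term of modulus $p^{h/2}$, and the other classes contribute nothing.
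\end{proof}

The next lemma is the $q$-analogue of van der Corput's third derivative estimate (compare \cite{HB}). We follow Davidson \cite[\S3]{D} in making the shift divisible by every prime factor of the modulus.

\begin{lemma}\label{l32}
Let $0<\beta\le\frac14$ and $Y\le X\le Y^n$. Suppose that $r\in\sR$ satisfies $r^k\ll X^{3-6\beta}$, and let $q\mid r^k$ and $(a,q)=1$. Put $\chi(x)=1_{(x,r)=1}e(ax^k/q)$. Then for $Z\ll X$ one has
\[
\sum_{x\le Z}\chi(x)=Z\langle\chi\rangle+O(X^{1-\beta}Y^{1/2}).
\]
\end{lemma}

\begin{proof}
When $q\le X^{2-2\beta}$, this is contained in Lemma \ref{l31}. Suppose then that $q>X^{2-2\beta}$. The main term is now $O(Xq^{-1/2})$, which is negligible. By M\"obius inversion we may assume that $r$ is the product of the primes dividing $q$.

Note that $r\ll X^{1-2\beta}$. Starting from $r$ and adjoining one prime at a time, we find $B$ with
\[
r\mid B,\qquad B\mid q,\qquad X^{1-2\beta}\le B\ll X^{1-2\beta}Y.
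\]
If $B>X$, the assertion is trivial. Otherwise put $H=\lceil X/B\rceil$. Van der Corput's inequality gives
\[
\Bigl|\sum_{x\le Z}\chi(x)\Bigr|^2\ll XB+\frac XH\sum_{1\le h<H}|S_h|,\qquad
S_h=\sum_{x\le Z-Bh}\chi(x+Bh)\overline{\chi(x)}.
\]
We have $(x+Bh)^k-x^k=Bh\Psi(x)$, where $\Psi\in\Z[x]$ and $\Psi\equiv kx^{k-1}\pmod r$. Hence Lemma \ref{l31} applies to $S_h$, with $t=k-1$ and modulus $(q/B)/(h,q/B)$. Since $X/Y\ll q/B\ll X^{2-4\beta}$, it gives
\[
S_h\ll (h,q)^{1/2}(XY)^{1/2}+X^{1-2\beta}\log X.
\]
The number $q$ has $O(1)$ divisors, so $\sum_{h<H}(h,q)^{1/2}\ll H$. As $\beta\le\frac14$, the square of our sum is therefore $O(X^{2-2\beta}Y)$.
\end{proof}

\section{Large values at rational translates}
In this section and the next, $I$ is non-empty, $X=Y^{|I|}$, and $F$ is a sum of type $I$. For $J\subseteq I$ and $d\in\sD_J$, let $F_d$ be the part of $F$ in which $d\mid x$. Then $F_d(\alpha)$ is a sum of type $I\setminus J$ evaluated at $d^k\alpha$, and
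\begin{equation}\label{4.1}
F=\sum_{d\in\sD_J}F_d,\qquad\int_\T|F_d|^s\d\alpha\le M_s(I\setminus J).
\end{equation}
We write $\sD^*$ for the union of the sets $\sD_J$ with $J\subseteq I$.

Let $\grG$ be the finite subgroup of $\T$ generated by the numbers $p^{-k}$ with $p\in\sP_i$ and $i\in I$. For $\gamma\in\grG$, let $q(\gamma)$ be its denominator, and let $r(\gamma)$ be the product of the primes dividing $q(\gamma)$. There is a unique partial fraction decomposition $\gamma=\sum_{p\mid r(\gamma)}\gamma_p$, where $q(\gamma_p)$ is a power of $p$.

We call $\alpha\in\T$ \emph{regular} if
\begin{equation}\label{4.2}
|F_d(\alpha-\xi)|\le q(\xi)^{1/2}|F(\alpha)|/\log Y
\end{equation}
for all pairs $(d,\xi)\in\sD^*\times\grG$ other than $(1,0)$. The remaining points are easily disposed of.

\begin{lemma}\label{l41}
Let $\mathfrak I$ be the set of points that are not regular. Then for $s\ge6$ one has
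\[
\int_{\mathfrak I}|F|^s\d\alpha\le\frac12\int_\T|F|^s\d\alpha+O\Bigl((\log Y)^s\sum_{\emptyset\ne J\subseteq I}Y^{|J|}M_s(I\setminus J)\Bigr).
\]
\end{lemma}

\begin{proof}
For $\alpha\in\mathfrak I$ we have
\[
|F(\alpha)|^s\le(\log Y)^s\sum_{(d,\xi)\ne(1,0)}q(\xi)^{-s/2}|F_d(\alpha-\xi)|^s.
\]
A non-zero element of $\grG$ has denominator exceeding $Y$, whence
\[
\sum_{\xi\ne0}q(\xi)^{-s/2}\le\sum_{q>Y}q^{1-s/2}\ll Y^{-1}.
\]
Now integrate, using \eqref{4.1} for the terms with $d>1$.
\end{proof}

We come to the large values estimate. As in \cite{CD}, the proof is by the Hal\'asz--Montgomery method. What is new is that the translates need not share a modulus.

\begin{lemma}\label{l42}
Let $0<\beta\le\frac14$, let $V>0$ satisfy $V^2\ge X^{2-\beta}Y$, and let $\alpha\in\T$. Suppose that $\sS\subseteq\grG$ has the following properties.
\begin{enumerate}
\item[(i)] For $\gamma,\gamma'\in\sS$, one has $r(\gamma)\in\sD^*$ and $\operatorname{lcm}(r(\gamma),r(\gamma'))^k\ll X^{3-6\beta}$.
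\item[(ii)] For $\gamma\in\sS$, the point $\alpha+\gamma$ is regular and $|F(\alpha+\gamma)|\ge V$.
\end{enumerate}
Then $|\sS|\ll X^2V^{-2}$.
\end{lemma}

\begin{proof}
For $\gamma\in\sS$ and $p\mid r(\gamma)$, let $\mu(\gamma_p)$ be the mean value of $1_{p\nmid x}e(\gamma_px^k)$. By Lemma \ref{l31}, we have $\mu(\gamma_p)\ll q(\gamma_p)^{-1/2}$. Define
\[
\psi_\gamma(x)=\prod_{p\mid r(\gamma)}\bigl(1_{p\nmid x}e(\gamma_px^k)-\mu(\gamma_p)\bigr).
\]

Since $p^k\gamma_p=0$, the factor at $p$ equals $e(\gamma_px^k)-1_{p\mid x}-\mu(\gamma_p)$. Multiply out the product. In a given term, let $d$ be the product of the primes at which the second summand is chosen. Let $\xi$ be the sum of the $\gamma_p$ over the primes at which the third is chosen. We see that
\[
\sum_{x\in\sD_I}c_xe(\alpha x^k)\psi_\gamma(x)-F(\alpha+\gamma)
\]
is a sum of $O(1)$ terms of size $O(q(\xi)^{-1/2}|F_d(\alpha+\gamma-\xi)|)$, each with $(d,\xi)\ne(1,0)$. By \eqref{4.2}, the sum over $x$ therefore has modulus at least $V/2$.

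Choose $Z\asymp X$ exceeding all elements of $\sD_I$. For suitable complex numbers $\omega_\gamma$ of modulus $1$, Cauchy's inequality gives
\begin{equation}\label{4.3}
|\sS|^2V^2\ll X\sum_{x\le Z}\Bigl|\sum_{\gamma\in\sS}\omega_\gamma\psi_\gamma(x)\Bigr|^2.
\end{equation}
Each product $\psi_\gamma\overline{\psi_{\gamma'}}$ is a linear combination, with bounded coefficients, of $O(1)$ functions $1_{(x,r)=1}e(ax^k/q)$. Here $r\mid\operatorname{lcm}(r(\gamma),r(\gamma'))$ and $q\mid r^k$. By (i) and Lemma \ref{l32}, the right hand side of \eqref{4.3} is
\begin{equation}\label{4.4}
\ll X^2\Bigl\langle\Bigl|\sum_{\gamma\in\sS}\omega_\gamma\psi_\gamma\Bigr|^2\Bigr\rangle+|\sS|^2X^{2-\beta}Y^{1/2}.
\end{equation}
The last term is $o(|\sS|^2V^2)$, and may be discarded.

Each local factor of $\psi_\gamma$ has mean zero. By the Chinese remainder theorem, $\psi_\gamma$ and $\psi_{\gamma'}$ are therefore orthogonal when $r(\gamma)\ne r(\gamma')$. Now consider the set $\sS_r$ of those $\gamma\in\sS$ with $r(\gamma)=r$. On functions modulo $r^k$, the operation of subtracting the mean at each prime $p\mid r$ is an orthogonal projection. It sends $1_{(x,r)=1}e(\gamma x^k)$ to $\psi_\gamma$. Also, a unit modulo $r^k$ has at most $k^n$ roots of order $k$. Hence
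\begin{align*}
\Bigl\langle\Bigl|\sum_{\gamma\in\sS_r}\omega_\gamma\psi_\gamma\Bigr|^2\Bigr\rangle
&\le r^{-k}\sum_{\substack{x\bmod r^k\\(x,r)=1}}\Bigl|\sum_{\gamma\in\sS_r}\omega_\gamma e(\gamma x^k)\Bigr|^2\\
&\le k^nr^{-k}\sum_{u\bmod r^k}\Bigl|\sum_{\gamma\in\sS_r}\omega_\gamma e(\gamma u)\Bigr|^2=k^n|\sS_r|.
\end{align*}
The mean value in \eqref{4.4} is thus $O(|\sS|)$, and the lemma follows.
\end{proof}

\section{A recursion for permissible exponents}
We work on one coset $\sC$ of $\grG$ in $\T$ at a time. For $J\subseteq I$ put
\[
W_s(J)=\sum_{m\in\sD_J}\sum_{\alpha\in\sC}|F_m(\alpha)|^s.
\]
The average of $|\grG|^{-1}\sum_{\alpha\in\sC}\phi(\alpha)$ over all cosets is $\int_\T\phi\d\alpha$. By \eqref{4.1}, the average of $|\grG|^{-1}W_s(J)$ is therefore $O(Y^{|J|}M_s(I\setminus J))$.

Let $E$ be a linearly ordered subset of $\sC$. For $\alpha\in E$ and $m\in\sD_J$, let $\rho_m(\alpha)$ be the number of $\alpha'\in E$ that do not precede $\alpha$ and satisfy $m^k\alpha'=m^k\alpha$. Thus $\rho_m(\alpha)\ge1$. We call a subset of $\sC$ \emph{$(J,\Lambda)$-thin} if it can be so ordered that
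\[
\sum_{m\in\sD_J}\rho_m(\alpha)\le\Lambda\qquad\text{for each of its points }\alpha.
\]

\begin{lemma}\label{l51}
If $s\ge2$ and $E$ is $(J,\Lambda)$-thin, then
\[
\sum_{\alpha\in E}|F(\alpha)|^s\ll\Lambda Y^{|J|(s-2-k)}W_s(J)\log Y.
\]
\end{lemma}

\begin{proof}
By \eqref{4.1} and two applications of H\"older's inequality, for $\alpha\in E$ we have
\begin{align*}
|F(\alpha)|^s&\le\Bigl(\sum_{m\in\sD_J}\rho_m(\alpha)^{1/(s-1)}\Bigr)^{s-1}\sum_{m\in\sD_J}\frac{|F_m(\alpha)|^s}{\rho_m(\alpha)}\\
&\le\Lambda|\sD_J|^{s-2}\sum_{m\in\sD_J}\frac{|F_m(\alpha)|^s}{\rho_m(\alpha)}.
\end{align*}
Each fibre of the map $\alpha\mapsto m^k\alpha$ on $\sC$ has $m^k$ points, and $F_m$ is constant on it. On the points of $E$ in one fibre, $\rho_m$ takes distinct values. Hence
\[
\sum_{\alpha\in E}\frac{|F_m(\alpha)|^s}{\rho_m(\alpha)}\le\frac{1+\log m^k}{m^k}\sum_{\alpha\in\sC}|F_m(\alpha)|^s.
\]
The lemma follows, since $|\sD_J|\ll Y^{|J|}$ and $m\asymp Y^{|J|}$.
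\end{proof}

The next lemma splits a set of large values into thin sets. The gain over the treatment of a single modulus lies in the absence of a factor $Y^{|J|}$ in part (ii).

\begin{lemma}\label{l52}
Let $\beta$ and $V$ be as in Lemma \ref{l42}, and let $J\subseteq I$. Let $S$ be a set of regular points of $\sC$ at which $|F|\ge V$.
\begin{enumerate}
\item[(i)] If $Y^{k|J|}\le X^{3-6\beta}$, then $S$ is $(J,O(Y^{|J|}X^2V^{-2}))$-thin.
\item[(ii)] If $Y^{2k|J|}\le X^{3-6\beta}$, then $S$ is the union of a $(J,O(X^2V^{-2}))$-thin set $E_0$ and of sets $E_i$ $(i\in J)$, where $E_i$ is $(\{i\},O(Y))$-thin.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), fix $\alpha\in S$ and $m\in\sD_J$. Apply Lemma \ref{l42} to the set of $\gamma$ with $m^k\gamma=0$ and $\alpha+\gamma\in S$. This gives $\rho_m(\alpha)\ll X^2V^{-2}$ for any ordering, and we sum over $m$.

For (ii), call two points of $\sC$ \emph{$i$-neighbours} if their difference $\xi$ has $r(\xi)\in\sP_i$. We delete points from $S$ one at a time. Suppose that, for some $i\in J$, a point of the current set has fewer than $Y$ $i$-neighbours in the current set. We then delete that point and place it in $E_i$. When no further deletion is possible, let $E_0$ be the set that remains.

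Order $E_i$ by time of deletion. Then for $\alpha\in E_i$ we have
\[
\sum_{p\in\sP_i}\rho_p(\alpha)\le|\sP_i|+Y\ll Y,
\]
so $E_i$ is as required.

Every point of $E_0$ has at least $Y$ $i$-neighbours in $E_0$, for each $i\in J$. Fix $\alpha\in E_0$, and for $K\subseteq J$ put
\[
\sS(K)=\{\gamma\in\grG:r(\gamma)\in\sD_K\text{ and }\alpha+\gamma\in E_0\}.
\]
Let $i\in J\setminus K$ and $\gamma\in\sS(K)$. If $\alpha+\gamma+\xi\in E_0$ is an $i$-neighbour of $\alpha+\gamma$, then $\gamma+\xi\in\sS(K\cup\{i\})$. The partial fraction decomposition of $\gamma+\xi$ determines both $\gamma$ and $\xi$. Thus $|\sS(K\cup\{i\})|\ge Y|\sS(K)|$.

Lemma \ref{l42} applies to $\sS(J)$, because the least common multiples that occur there are $O(Y^{2|J|})$. It follows that
\[
|\sS(K)|\le Y^{|K|-|J|}|\sS(J)|\ll Y^{|K|-|J|}X^2V^{-2}.
\]
An element $\gamma\in\sS(K)$ satisfies $m^k\gamma=0$ for $O(Y^{|J|-|K|})$ values of $m\in\sD_J$. Hence, for any ordering of $E_0$,
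\[
\sum_{m\in\sD_J}\rho_m(\alpha)\ll\sum_{K\subseteq J}Y^{|J|-|K|}|\sS(K)|\ll X^2V^{-2}.\qedhere
\]
\end{proof}

We can now establish the recursion. The case $\nu=0$ is an instance of the method of \cite{CD,D}, and the case $\nu=1$ is the main new estimate.

\begin{theorem}\label{t53}
Let $s\ge k$, and suppose that $\Delta>0$ is permissible at order $s$. Let $\nu\in\{0,1\}$, and suppose that
\[
\beta=\frac{3(\Delta+\nu)}{(1+\nu)k+6(\Delta+\nu)}
\]
satisfies $\beta\le\frac14$. Then $\Delta^*=\max\{\Delta-\beta,0\}$ is permissible at order $s+2$.
\end{theorem}

\begin{proof}
Put $\theta=\beta/(\Delta+\nu)$, so that $(1+\nu)k\theta=3-6\beta$. Fix $\eps>0$, let $C$ be the number in \eqref{2.1}, and write
\[
T(l)=Y^{l(s+2-k+\Delta^*+\eps)+C+\Delta+2}.
\]
We show by induction on $l=|I|$ that $M_{s+2}(I)\ll T(l)$. The case $l=0$ is trivial. Let $l\ge1$, and let $F$ be of type $I$.

By \eqref{2.1}, the points at which $|F|^2\le X^{2-\beta}Y$ contribute to $\int_\T|F|^{s+2}\d\alpha$ at most
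\[
X^{2-\beta}YM_s(I)\ll T(l).
\]
Next, for $\emptyset\ne J\subseteq I$, the inductive hypothesis gives
\[
Y^{|J|}M_{s+2}(I\setminus J)\ll Y^{-|J|(s+1-k)}T(l)\le Y^{-1}T(l).
\]
So by Lemma \ref{l41}, the points that are not regular contribute at most half of the whole integral, plus $O(T(l))$.

The remaining points lie in $O(\log Y)$ sets $\mathfrak S_V$ of regular points with $V\le|F|<2V$, where $V^2\ge X^{2-\beta}Y$. Choose $J\subseteq I$ with $|J|=j=\lfloor\theta l\rfloor$. For each coset $\sC$, apply Lemma \ref{l52} to $S=\mathfrak S_V\cap\sC$, using part (i) when $\nu=0$ and part (ii) when $\nu=1$. In the former case take $E_0=S$ and $E_i=\emptyset$. In both cases $E_0$ is $(J,O(Y^{(1-\nu)j}X^2V^{-2}))$-thin.

We apply Lemma \ref{l51} to the sets $E_i$ at order $s+2$. On $E_0$ we use $|F|^2\le4V^2$, and apply that lemma at order $s$. Thus
\[
\sum_{\alpha\in S}|F(\alpha)|^{s+2}\ll\Bigl(\sum_{i\in J}Y^{s+1-k}W_{s+2}(\{i\})+X^2Y^{j(s-1-k-\nu)}W_s(J)\Bigr)\log Y.
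\]
On averaging over the cosets, we obtain
\begin{equation}\label{5.1}
\frac1{\log Y}\int_{\mathfrak S_V}|F|^{s+2}\d\alpha\ll\sum_{i\in J}Y^{s+2-k}M_{s+2}(I\setminus\{i\})+X^2Y^{j(s-k-\nu)}M_s(I\setminus J).
\end{equation}

By the inductive hypothesis, the sum over $i$ is $O(Y^{-\Delta^*-\eps}T(l))$. By \eqref{2.1}, the last term is $O(Y^A)$, where
\[
A=l(s+2-k+\Delta+\eps)-j(\Delta+\nu)+C.
\]
Since $j(\Delta+\nu)\ge\beta l-\Delta-1$, we have $Y^A\le Y^{-1}T(l)$. These savings absorb the logarithm in \eqref{5.1} and the sum over $V$. On collecting the contributions, we find that $\int_\T|F|^{s+2}\d\alpha\ll T(l)$, and this completes the induction.
\end{proof}

\section{From mean values to representations}
For eighth powers we shall have no variable to spare, so the circle method must be applied directly to the sums of \S2. We attach a short unrestricted factor to each variable, as in \cite{D}.

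\begin{theorem}\label{t61}
Suppose that $0$ is permissible at order $v$. Then $G(k)\le s$ for every integer $s$ with $s>v$ and $s\ge4k$.
\end{theorem}

\begin{proof}
Let $N$ be large, and put $P=N^{1/k}$, $Y=P^{1/(n+1)}$ and $\sD=\sD_{\{1,\dots,n\}}$. Define
\[
f(\alpha)=\sum_{d\in\sD}\sum_{1\le y\le Y}e(\alpha d^ky^k).
\]
The products $dy$ are distinct and $O(P)$. Also $dY\ge P$ for each $d\in\sD$, and $|\sD|Y\gg P(\log P)^{-n}$. It suffices to show that $\int_\T f(\alpha)^se(-N\alpha)\d\alpha>0$.

Put $c=2^{-k-1}$. By Minkowski's inequality and \eqref{2.1},
\[
\int_\T|f|^v\d\alpha\le Y^vM_v(\{1,\dots,n\})\ll P^{v-k}Y^{n\eps+k+C}.
\]
Here $C$ is independent of $n$. We may therefore fix $\eps$, and then $n\ge4$, so that
\begin{equation}\label{6.1}
\int_\T|f|^v\d\alpha\ll P^{v-k+c(s-v)/2}.
\end{equation}
From now on, $\eps$ again denotes an arbitrarily small positive number. Let $Q=Y^{1/4}$. Let $\mathfrak M$ be the union of the arcs $|q\alpha-a|\le QP^{-k}$ with $(a,q)=1$ and $q\le Q$, and put $\mathfrak m=\T\setminus\mathfrak M$.

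We first bound $f$ on $\mathfrak m$ by Vinogradov's bilinear method. On separating the first $\lfloor n/2\rfloor$ primes, we may write
\[
f(\alpha)=\sum_{u\le U}\sum_{z\le W}a_ub_ze(\alpha u^kz^k),
\]
with $a_u,b_z\in\{0,1\}$, $UW\asymp P$ and $U,W\gg P^{1/3}$. Put $w=2^{k-1}$. H\"older's inequality, applied in each variable in turn, gives
\[
|f(\alpha)|^{w^2}\ll P^{w(w-1)}\Bigl|\sum_{g\le wU^k}\sum_{h\le wW^k}A_gB_he(\alpha gh)\Bigr|.
\]
Here $|A_g|$ is at most the number of representations of $g$ as a sum of $w$ powers $u^k$ with $u\le U$, and likewise for $B_h$. By Hua's lemma \cite[Lemma 2.5]{V97},
\[
\sum_g|A_g|^2\ll U^{2w-k+\eps},\qquad\sum_h|B_h|^2\ll W^{2w-k+\eps}.
\]
When $\alpha\in\mathfrak m$, Dirichlet's theorem supplies coprime $a$ and $q$ with $Q<q\le P^k/Q$ and $|\alpha-a/q|\le q^{-2}$. Cauchy's inequality and \cite[Lemma 2.2]{V97} then yield
\[
|f(\alpha)|^{w^2}\ll P^{w^2+\eps}(q^{-1}+P^{-k/3}+qP^{-k})^{1/2}.
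\]
Hence there is $\kappa>0$ such that $|f|\le P^{1-\kappa}$ on $\mathfrak m$.

Next we bound the measure of the largest values, by an argument of Bourgain \cite{Bou}. Let $\delta\ge P^{-c}$, and let $E$ be the set on which $|f|\ge\delta P$. Choose $Z\asymp P$ exceeding all the products $dy$, and put $g(\alpha)=\sum_{x\le Z}e(\alpha x^k)$. By duality and Cauchy's inequality,
\[
\delta^2P^2\operatorname{mes}(E)^2\ll P\iint_{E\times E}|g(\alpha-\alpha')|\d\alpha\d\alpha'.
\]
Let $\mathfrak N$ be the union of the arcs $|q\alpha-a|\le(2k)^{-1}Z^{1-k}$ with $q\le Z$. Outside $\mathfrak N$, Weyl's inequality gives $g\ll P^{1-4c+\eps}$, and this part of the integral is absorbed by the left hand side. Moreover $\int_{\mathfrak N}|g|^{k+2}\d\alpha\ll P^2$ (see \cite[Lemma 5.1]{V89}). H\"older's inequality therefore shows that
\[
\delta^2P\ll\bigl(P^2/\operatorname{mes}(E)\bigr)^{1/(k+2)},
\]
or in other words $\operatorname{mes}(E)\ll\delta^{-2k-4}P^{-k}$.

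We use this bound for dyadic values of $\delta$ between $P^{-c}$ and $P^{-\kappa}$, and we use \eqref{6.1} where $|f|\le P^{1-c}$. Since $s>2k+4$, we deduce that for some $\eta>0$,
\begin{equation}\label{6.2}
\int_{\mathfrak m}|f|^s\d\alpha\ll P^{s-k-\eta}.
\end{equation}

It remains to treat the major arcs. Put
\[
S(q,a)=\sum_{x=1}^qe(ax^k/q),\qquad v_d(\lambda)=\frac1d\int_0^{dY}e(\lambda u^k)\d u.
\]
For $q\le Q$, each $d\in\sD$ is coprime to $q$, so that $S(q,ad^k)=S(q,a)$. By partial summation in $y$, for $\alpha=a/q+\lambda\in\mathfrak M$ we have
\[
f(\alpha)=q^{-1}S(q,a)\sum_{d\in\sD}v_d(\lambda)+O(|\sD|Q).
\]
The set $\mathfrak M$ has measure $O(Q^2P^{-k})$. Also $S(q,a)\ll q^{1-1/k}$ and $v_d(\lambda)\ll Y(1+P^k|\lambda|)^{-1/k}$. As $s\ge4k$, we may thus replace $f$ by its approximation, and then complete the singular series and the singular integral, with a total error $O((|\sD|Y)^sP^{-k}Q^{-1})$. Because $dY\ge P$, the upper limits in the integrals $v_d$ do not affect the value of the singular integral. Hence
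\[
\int_{\mathfrak M}f(\alpha)^se(-N\alpha)\d\alpha=\bigl(\mathfrak S(N)+o(1)\bigr)\frac{\Gamma(1+1/k)^s}{\Gamma(s/k)}\Bigl(\sum_{d\in\sD}\frac1d\Bigr)^sP^{s-k}.
\]
Here $\mathfrak S(N)$ is the usual singular series, and $\mathfrak S(N)\gg1$ for $s\ge4k$ by \cite[Theorem 4.6]{V97}. The right hand side is therefore $\gg P^{s-k}(\log P)^{-ns}$, and the theorem follows from \eqref{6.2}.
\end{proof}

\section{The proof of Theorem \ref{t2}}
Let $k=8$. The exponent $7$ is permissible at order $2$, and by (c) the exponent $0.68$ is permissible at order $24$. By Lemma \ref{l21}, it follows that $0.683$ is permissible at order $23.99$.

We apply Theorem \ref{t53} four times with $\nu=1$. Here
\[
\beta=\frac{3(\Delta+1)}{22+6\Delta},
\]
which is less than $\frac14$ for $\Delta\le1$. The calculation is shown in Table \ref{tab2}. Each value of $\beta$ is rounded down, and each new exponent is rounded up.

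\begin{table}[h]
\begin{tabular}{cccccc}
\toprule
order&23.99&25.99&27.99&29.99&31.99\\
$\Delta$&0.683&0.490&0.311&0.147&0\\
$\beta$&0.1934&0.1792&0.1647&0.1503&\\
\bottomrule
\end{tabular}\\[6pt]
\caption{Permissible exponents for eighth powers.}\label{tab2}
\end{table}

Thus $0$ is permissible at order $31.99$, and Theorem \ref{t61} gives $G(8)\le32$.

The reverse inequality is classical. An odd eighth power is congruent to $1$ modulo $32$, and an even one is divisible by $256$. So a multiple of $32$ that is a sum of at most $31$ eighth powers must be divisible by $256$. No integer congruent to $32$ modulo $256$ is such a sum, and hence $G(8)\ge32$. This completes the proof of Theorem \ref{t2}.

\section{The proofs of Theorems \ref{t1} and \ref{t3}}
Let $k\ge9$. We use Theorem \ref{t53} with $\nu=1$ when $\Delta\le1$, and with $\nu=0$ otherwise. Accordingly, put
\[
\beta(x)=\frac{3(x+1)}{2k+6(x+1)}\quad(0\le x\le1),\qquad\beta(x)=\frac{3x}{k+6x}\quad(1\le x\le k/6).
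\]
This function is continuous and increasing, and it is at most $\frac14$. Hence, when $s\ge k$ and $\Delta\le k/6$, the step
\begin{equation}\label{8.1}
(s,\Delta)\mapsto(s+2,\max\{\Delta-\beta(\Delta),0\})
\end{equation}
preserves permissibility. For $\Delta=0$ this follows from the trivial estimate for $F$.

\begin{proof}[The proof of Theorem \ref{t3}]
Put $v=H(k)-10^{-3}$, and let $s\in[3k-2,3k)$ be such that $v-s$ is an even integer. Linear interpolation between consecutive exponents in (a) gives an exponent below $k/6$ that is permissible at order $s$. We then apply \eqref{8.1} exactly $(v-s)/2$ times. For each $k$ in Table \ref{tab}, the last value of $\Delta-\beta(\Delta)$ is negative.

For example, when $k=9$, $14$ and $16$, the initial orders are $25.999$, $41.999$ and $46.999$. The initial exponents are below $1.004$, $1.505$ and $1.856$, and the last values are below $-0.007$, $-0.001$ and $-0.006$, respectively.

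Thus $0$ is permissible at order $v$. Since $H(k)\ge4k$, the conclusion follows from Theorem \ref{t61}.
\end{proof}

\begin{proof}[The proof of Theorem \ref{t1}]
Suppose first that $k\ge21$, and define
\[
\Theta(\Delta)=\int_0^\Delta\frac{2\d x}{\beta(x)}.
\]
Since $\beta$ is increasing, each step \eqref{8.1} either produces the exponent $0$ or lowers $\Theta$ by at least $2$. So if $\Delta\le k/6$ is permissible at order $s\ge k$, then $0$ is permissible at order $s+2j$ for every integer $j\ge\Theta(\Delta)/2$. For $\Delta\ge1$, integration gives
\[
\Theta(\Delta)=\tfrac23k\log(4\Delta)+4\Delta.
\]

Put $v=k(\frac23\log k+2.995)$, and recall the function $\delta(s)$ from (b). The orders $s$ with $\frac19\le\delta(s)\le\frac18$ form an interval of length $k(\log\frac98+\frac1{72})>2$. Choose $s$ in this interval so that $v-s$ is an even integer, and write $\delta=\delta(s)$.

The second derivative of $k\delta(s)$ is $\delta(s)/(k(1+\delta(s))^3)$, which is at most $4/(27k)$. By (b) and interpolation between consecutive even orders, the exponent $\Delta=k\delta+1/(13k)$ is therefore permissible at order $s$. We have $1\le k\delta\le\Delta\le k/6$, and $\Theta'(x)\le10$ for $x\ge k/9$. Consequently
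\begin{align*}
s+\Theta(\Delta)&\le k(1-\delta-\log\delta)+\tfrac23k\log(4k\delta)+4k\delta+\frac{10}{13k}\\
&=\tfrac23k\log k+k\bigl(1+3\delta-\tfrac13\log\delta+\tfrac23\log4\bigr)+\frac{10}{13k}.
\end{align*}
The last bracket increases with $\delta$ on $[\frac19,\frac18]$, so it is at most $\frac{11}8+\frac73\log2<2.993$. Also $10/(13k)<0.002k$. Hence $s+\Theta(\Delta)<v$, and $0$ is permissible at order $v$. Theorem \ref{t61} now gives the stated bound for $k\ge21$.

For $8\le k\le20$, the bound follows from Theorems \ref{t2} and \ref{t3}. For $1\le k\le7$, its values are $3$, $7$, $12$, $16$, $21$, $26$ and $31$. These cases are covered by the classical results $G(1)=1$, $G(2)=4$, $G(3)\le7$ and $G(4)=16$, together with the bounds $G(5)\le17$, $G(6)\le24$ and $G(7)\le31$ of \cite{VW}, \cite{VW2} and \cite{W16}. This completes the proof.
\end{proof}

\end{document}
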